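\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Neci}{Ne\v{c}iporuk}
\newcommand{\RS}{\mathbf{RS}}
\newcommand{\NBP}{\mathbf{NBP}}
\newcommand{\PBP}{{\oplus}\mathbf{BP}}
\newcommand{\SP}{\mathbf{SP}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\STCON}{\mathrm{STCON}}
\newcommand{\PATH}{{\oplus}\mathrm{PATH}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\cov}{cov}

\title{Polynomial separations between nondeterministic branching programs,
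switching-and-rectifier networks and span programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Polynomial gaps are established between three classical nondeterministic
models of computation, with no restriction on negations or on the number of
times a variable is read. Directed connectivity on $N$ vertices, which has
switching-and-rectifier networks of size $N^2$, is shown to require acyclic
nondeterministic branching programs of size $N^{5/2-o(1)}$. An explicit cubic
form over $\F_2$, which has span programs of size $O(N^2)$, is shown to require
switching-and-rectifier networks of size $\Omega(N^{5/2}/\log N)$, cycles being
allowed. In particular, cycles cannot be removed from a network at nearly
linear cost, and networks cannot simulate linear algebra at nearly linear cost.
\end{abstract}

\section{Introduction}

Non-uniform logarithmic space with nondeterminism or counting is described by
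several closely related models. A \emph{switching-and-rectifier network} is a
directed graph, some of whose arcs are labelled by literals, that accepts when
its source is connected to its target. A \emph{nondeterministic branching
program} is an acyclic network. A \emph{span program}, introduced by Karchmer
and Wigderson~\cite{KW93}, replaces connectivity by linear dependence. In each
case the size is the number of occurrences of literals; see~\cite{Raz91,Juk12}
for background. Over a suitable field $K$, the resulting measures satisfy
\begin{equation}\label{eq:chain}
\tfrac12\,\SP_K(f)\;\le\;\RS(f)\;\le\;\NBP(f).
\end{equation}

How much is lost in these two inequalities? Unrolling a network of size $s$
gives an acyclic one of size $s^2$, and one would like to know whether size
$s^{1+o(1)}$ is always enough. The basic test case is directed connectivity on
$N$ vertices. It has a trivial network of size $N^2$, while the Bellman--Ford
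algorithm gives a branching program of size $O(N^3)$. One would also like to
know whether a span program of size $s$ can always be replaced by a network of
size $s^{1+o(1)}$. As far as we are aware, both questions were open.

The difficulty lies in the lower bound techniques available. The method of
\Neci~\cite{Nec66} gives explicit functions of $n$ variables that require size
$\Omega(n^{3/2}/\log n)$, as observed by Pudl\'ak~\cite{Pud87} for networks and
by Karchmer and Wigderson~\cite{KW93} for span programs over $\F_2$. But it
uses only the fact that a device of size $s$ can be described by $O(s^2)$ bits,
and so gives the same bound in all these models. Beame, Grosshans, McKenzie and
Segoufin~\cite{BGMS16} showed, for nondeterministic and parity branching
programs, that no better use can be made of the number of subfunctions. The
bounds of Razborov~\cite{Raz90} for symmetric functions and of
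Okol'nishnikova~\cite{Oko05} for codes rest on other ideas, but exceed $n$ by
at most a logarithmic factor. Much more is known under restrictions. For
instance, Babai, G\'al and Wigderson~\cite{BGW99} separated \emph{monotone}
span programs superpolynomially from monotone circuits, and Volk~\cite{Vol26}
recently proved a nearly quadratic bound on the number of arcs in
\emph{read-once} parity branching programs.

In this paper we answer both questions in the negative. We keep \Neci's idea of
charging the device separately for each block of variables, but we replace the
number of subfunctions by two finer quantities, one for each model.

For networks with cycles, we show that a subgraph with few arcs always accepts
a small but non-negligible fraction of the accepted inputs. The reason is that
a shortest accepting path has no shortcuts, and all such paths fit into a few
sparse subgraphs. The proof of this fact adapts the container algorithm of
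Kleitman and Winston~\cite{KW82} from independent sets to directed paths.
Deriving a contradiction from a short description that is correct on a small
fraction of the inputs is the principle of cell sampling~\cite{PTW10}, which
was applied to bilinear forms over $\F_2$ in~\cite{NR20}. Tal~\cite{Tal17} used
weak approximations in a similar spirit for De Morgan formulas.

For acyclic programs, we bound the number of functions that can each be
identified by a few accepted inputs. Here we combine the linear independence
argument of R\'onyai, Babai and Ganapathy~\cite{RBG01} with a grading that
comes from a topological order. Networks with cycles violate this bound,
because they can visit all the edges of a large induced matching in a
Ruzsa--Szemer\'edi graph~\cite{RS78}. Such graphs have been used before in
streaming lower bounds for reachability~\cite{AR20}, also in combination with
permutation networks~\cite{AS23}.

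\paragraph{Summary of results}
\begin{itemize}
\item Span programs and parity branching programs can be polynomially smaller
than switching-and-rectifier networks (Theorem~\ref{thm:rs}). The lower bound
also applies to the parity of the number of triangles and to the determinant
modulo~$2$.
\item Switching-and-rectifier networks can be polynomially smaller than
nondeterministic and parity branching programs (Theorem~\ref{thm:acyclic}). The
separating function is directed connectivity, and the lower bound also applies
to bipartite perfect matching.
\item Hence both inequalities in~\eqref{eq:chain} can be off by a polynomial
factor, and each of the measures $\RS$ and $\PBP$ can exceed the other by a
polynomial factor. Table~\ref{tbl:summary} lists the bounds.
\end{itemize}

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|l|l|l|}
\hline
\textbf{Function} & \textbf{Upper bound} & \textbf{Lower bound}\\
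\hline
$\PATH_N$ & $\SP_{\F_2},\ \PBP\in O(N^2)$ & $\RS\in\Omega(N^{5/2}/\log N)$\\
\hline
Some $n$-ary function & $\SP_{\F_2},\ \PBP\in O(n)$ &
$\RS\in\Omega(n^{3/2}/\log n)$\\
\hline
$\STCON_N$ & $\RS\le N^2$ & $\NBP,\ \PBP\ge N^{5/2-o(1)}$\\
\hline
Some $n$-ary function & $\RS\le n$ & $\NBP,\ \PBP\ge n^{3/2-o(1)}$\\
\hline
\end{tabular}
\caption{The separations. The two explicit functions have $\Theta(N^2)$
variables, so every upper bound is linear in the input length.}
\label{tbl:summary}
\end{table}

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$, and $\log$ is the logarithm to base $2$. Paths in
digraphs are directed and do not repeat vertices.

\subsection{Subfunctions, covers and identifiable sets}

A \emph{subfunction} of a Boolean function $f$ on a set $V$ of its variables is
obtained by fixing all the variables outside $V$. We write $r_V(f)$ for the
number of such subfunctions. A function \emph{accepts} the inputs that it maps
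to $1$. In the next two definitions, $\cF$ is a set of functions
$\{0,1\}^V\to\{0,1\}$.

\begin{definition}
Let $0<\varepsilon\le1$. An \emph{$\varepsilon$-cover} of $\cF$ is a family
$\cA$ of subsets of $\{0,1\}^V$ such that for every $g\in\cF$ there is
$A\in\cA$ with
\[
A\subseteq g^{-1}(1)\qquad\text{and}\qquad |A|\ge\varepsilon\,|g^{-1}(1)|.
\]
The least cardinality of an $\varepsilon$-cover is denoted by
$\cov_\varepsilon(\cF)$.
\end{definition}

Thus $\cov_1(\cF)=|\cF|$, and $\cov_\varepsilon(\cF)$ is non-decreasing in
$\varepsilon$.

\begin{definition}
Let $m\ge1$. The set $\cF$ is \emph{$m$-identifiable} if for every $g\in\cF$
there is a set $A_g$ of at most $m$ inputs such that $g$ accepts all of $A_g$
and no other member of $\cF$ does.
\end{definition}

Every subset of an $m$-identifiable set is $m$-identifiable.

\subsection{Hard functions: Path Parity and Directed Connectivity}

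Our first function counts, modulo $2$, the paths that cross a graph with four
layers of $N$ vertices.

\begin{definition}
The \emph{Path Parity} function takes three $N\times N$ Boolean matrices
$X,Y,Z$ and returns
\[
\PATH_N(X,Y,Z)=\sum_{i,j,k,l\in[N]}x_{ij}\,y_{jk}\,z_{kl}\bmod 2 .
\]
For a fixed $Y\in\F_2^{N\times N}$, let $B_Y$ be the function of $2N$ variables
given by $B_Y(u,v)=u\tp Yv$, and let $\cB_N=\{B_Y\mid Y\ne0\}$.
\end{definition}

\begin{lemma}\label{lem:blocks}
There are $N$ disjoint sets of variables of $\PATH_N$ on each of which every
$B_Y$ occurs as a subfunction.
\end{lemma}

\begin{proof}
The $i$-th set consists of row $i$ of $X$ and column $i$ of $Z$. Fix $Y$, and
set all other entries of $X$ and $Z$ to $0$.
\end{proof}

The set $\cB_N$ has no small cover, even for exponentially small $\varepsilon$.

\begin{lemma}\label{lem:cover}
For all integers $0\le t\le N-3$, we have
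$\log\cov_{2^{-t}}(\cB_N)\ge(N-t-3)^2-1$.
\end{lemma}

\begin{proof}
Put $r=N-t-3$. If $Y\ne0$, then $u\tp Y\neq0$ for at least half of the vectors
$u$, so $B_Y$ accepts at least $2^{2N-2}$ inputs. In a smallest $2^{-t}$-cover,
every set $A$ therefore satisfies $|A|\ge2^{2N-t-2}=2^{N+r+1}$.

Fix such an $A$, and call $u$ \emph{rich} if $(u,v)\in A$ for at least $2^r$
vectors $v$. At most $2^{N+r}$ pairs of $A$ have a first component that is not
rich. At least $2^{N+r}$ pairs remain, so at least $2^r$ vectors are rich. Any
$2^r$ distinct vectors over $\F_2$ include $r$ linearly independent ones. We
can thus choose independent rich vectors $u_1,\dots,u_r$ and, for each
$a\in[r]$, independent vectors $v_{a1},\dots,v_{ar}$ with $(u_a,v_{ab})\in A$.
The $r^2$ matrices $u_av_{ab}\tp$ are then linearly independent.

If $B_Y$ accepts all of $A$, then $Y$ satisfies the $r^2$ independent linear
equations $u_a\tp Yv_{ab}=1$. Hence $A$ serves at most $2^{N^2-r^2}$ matrices
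$Y$, and the cover has at least $(2^{N^2}-1)/2^{N^2-r^2}\ge2^{r^2-1}$ members.
\end{proof}

\begin{definition}
The \emph{Directed Connectivity} function $\STCON_N$ has one variable for each
of the $N(N-1)$ possible arcs of a digraph on $[N]$. It accepts if the digraph
has a path from vertex $1$ to vertex $2$.
\end{definition}

We shall find a large identifiable set among its subfunctions. The construction
uses two classical results.
\begin{itemize}
\item (Behrend~\cite{Beh46}.) For every $q\ge2$ there is a set $S\subseteq[q]$
with $|S|\ge q\,2^{-O(\sqrt{\log q})}$ in which $b+b''=2b'$ holds only when
$b=b'=b''$.
\item (Bene\v{s}~\cite{Ben65}; see~\cite[Section 3.2]{Lei92}.) For every power
of two $L\ge2$ there is a digraph with $O(L\log L)$ vertices and arcs, having
$L$ \emph{entries} of in-degree $0$ and $L$ other vertices, the \emph{exits},
of out-degree $0$, with the following property. For every bijection from the
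entries to the exits, there are vertex-disjoint paths joining each entry to its
image.
\end{itemize}

\begin{lemma}\label{lem:gadget}
For every $q\ge2$ there are an integer $T\ge q\,2^{-O(\sqrt{\log q})}$, a
digraph with vertex set $W$ and arc set $V$, both of cardinality $O(q\log q)$,
two vertices $\sigma,\tau\in W$, and $2^{qT}$ sets $D$ of further arcs on $W$,
each disjoint from $V$, such that the following holds. For $y\subseteq V$, let
$g_D(y)=1$ if and only if $(W,y\cup D)$ has a path from $\sigma$ to $\tau$. Then
the functions $g_D$ are distinct and form a $q$-identifiable set.
\end{lemma}

\begin{proof}
Let $S=\{b_1,\dots,b_T\}$ be Behrend's set. Following Ruzsa and
Szemer\'edi~\cite{RS78}, put
\[
l_{ij}=i+b_j,\qquad r_{ij}=i+2b_j,\qquad
E=\{(l_{ij},r_{ij})\mid i\in[q],\ j\in[T]\}\subseteq[3q]^2 .
\]
The pair $(l_{ij},r_{ij})$ determines $b_j$ and then $i$, so these $qT$ pairs
are distinct. Moreover,
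\begin{equation}\label{eq:induced}
(l_{ij},r_{ij'})\in E\quad\Longrightarrow\quad j=j',
\end{equation}
because the hypothesis gives $2b_{j'}-b_j=r_{ij'}-l_{ij}\in S$.

Let $(W,V)$ be the Bene\v{s} digraph for the least power of two $L>6q$. Choose
distinct entries named $\sigma$ and $\mathrm{in}(r,c)$, and distinct exits
named $\tau$ and $\mathrm{out}(l,c)$, for $l,r\in[3q]$ and $c\in\{0,1\}$. For a
matrix $\gamma\in\{0,1\}^{q\times T}$, let $D_\gamma$ consist of the arcs
\[
\mathrm{out}(l_{ij},\gamma_{ij})\to\mathrm{in}(r_{ij},\gamma_{ij})
\qquad(i\in[q],\ j\in[T]).
\]
These arcs lead from exits back to entries, so none of them is in $V$.

For $i\in[q]$ and $\beta\in\{0,1\}^T$, choose vertex-disjoint paths
$\pi_0,\dots,\pi_T$ in $(W,V)$ with the following ends. The path $\pi_0$ starts
at $\sigma$, the path $\pi_T$ ends at $\tau$, and for $j\in[T]$ the path
$\pi_{j-1}$ ends at $\mathrm{out}(l_{ij},\beta_j)$ while $\pi_j$ starts at
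$\mathrm{in}(r_{ij},\beta_j)$. Let $y_{i,\beta}\subseteq V$ be the set of their
arcs.

\begin{claim}
$g_{D_\gamma}(y_{i,\beta})=1$ if and only if $\beta$ is the $i$-th row of
$\gamma$.
\end{claim}

If $\beta$ is that row, then arcs of $D_\gamma$ join $\pi_0,\dots,\pi_T$ into a
single path from $\sigma$ to $\tau$.

Conversely, consider a path from $\sigma$ to $\tau$ in
$(W,y_{i,\beta}\cup D_\gamma)$. Suppose that it visits the first vertex of
$\pi_{j-1}$, where $j\in[T]$; this is true for $j=1$. The paths
$\pi_0,\dots,\pi_T$ are disjoint and arcs of $D_\gamma$ leave only from exits,
so it must follow $\pi_{j-1}$ to $\mathrm{out}(l_{ij},\beta_j)$. It then takes
an arc of $D_\gamma$ to an entry $\mathrm{in}(r,\beta_j)$ with
$(l_{ij},r)\in E$. Since the path continues, this entry is the first vertex of
$\pi_{j'}$ for some $j'\in[T]$, and so $r=r_{ij'}$. By~\eqref{eq:induced},
$j'=j$. The arc just taken thus shows that $\gamma_{ij}=\beta_j$, and the path
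visits the first vertex of $\pi_j$. The claim follows by induction on $j$.

Now let $\gamma_i$ denote the $i$-th row of $\gamma$. By the claim,
$g_{D_{\gamma'}}$ accepts all of the $q$ inputs $y_{i,\gamma_i}$ if and only if
$\gamma'=\gamma$. This proves the lemma.
\end{proof}

\subsection{Networks, branching programs and span programs}

\begin{definition}
A \emph{(switching-and-rectifier) network} is a finite directed multigraph with
two distinct distinguished vertices, the source and the target. Each arc is
either a \emph{contact}, labelled by a variable or its negation, or an
unlabelled \emph{rectifier}. On a given input, an arc is \emph{open} if it is a
rectifier or if its label is true. The network accepts if some path of open
arcs leads from the source to the target. Its \emph{size} is its number of
contacts.

A \emph{nondeterministic branching program} is an acyclic network. A
\emph{parity branching program} is an acyclic network that accepts instead when
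the number of open paths from the source to the target is odd. The least sizes
needed to compute $f$ in these three models are $\RS(f)$, $\NBP(f)$ and
$\PBP(f)$.
\end{definition}

\begin{definition}
A \emph{span program} over a field $K$ consists of a target vector and a finite
list of vectors, some of which are labelled by literals. It accepts if the
target is spanned by the unlabelled vectors together with those whose labels
are true. Its size is the number of labelled vectors, and $\SP_K(f)$ is the
least size needed to compute $f$.
\end{definition}

\begin{remark}
Unlabelled vectors can be removed by passing to a quotient space, so $\SP_K$ is
the measure of~\cite{KW93}. Branching programs are often defined with states
that test a variable and have arbitrary sets of $0$-successors and
$1$-successors. Each such state can be replaced by two contacts followed by
rectifiers. Our lower bounds therefore hold for the number of states, up to a
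factor of $2$, and of course for the total number of arcs.
\end{remark}

\begin{lemma}\label{lem:restrict}
Let $\M\in\{\RS,\NBP,\PBP\}$. Suppose that a device of the corresponding type
computes $f$ and has $s$ contacts labelled by literals on $V$. Then
$\M(g)\le s$ for every subfunction $g$ of $f$ on $V$.
\end{lemma}

\begin{proof}
Fix the variables outside $V$. Delete the contacts that become false, and turn
those that become true into rectifiers. This preserves the open paths and
creates no cycle.
\end{proof}

\section{Upper Bounds}

The upper bounds of Table~\ref{tbl:summary} follow from the next two
propositions.

\begin{proposition}\label{prop:upper}
We have $\RS(\STCON_N)\le N^2$, $\PBP(\PATH_N)\le3N^2$ and $\PBP(B_Y)\le2N$.
The functions of Lemma~\ref{lem:gadget} satisfy $\RS(g_D)\le|V|$.
\end{proposition}

\begin{proof}
For $\STCON_N$, label each arc of the complete digraph by its own variable. For
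$g_D$, do the same with the arcs of $V$ and add those of $D$ as rectifiers.

For $\PATH_N$, take four layers of $N$ vertices and join consecutive layers by
contacts labelled by the entries of $X$, $Y$ and $Z$ respectively. Add
rectifiers from the source to the first layer and from the last layer to the
target. For $B_Y$, take two layers. Join the source to vertex $j$ of the first
layer by a contact $u_j$, join vertex $k$ of the second layer to the target by
a contact $v_k$, and put a rectifier from $j$ to $k$ whenever $y_{jk}=1$.
\end{proof}

The following simulations are standard (see~\cite{KW93} for parity branching
programs), and we prove them for completeness. The second one
gives~\eqref{eq:chain}.

\begin{proposition}\label{prop:span}
Let $K=\F_2(z_1,z_2,\dots)$. For every Boolean function $f$,
\[
\SP_K(f)\le\SP_{\F_2}(f)\le2\,\PBP(f)\qquad\text{and}\qquad
\SP_K(f)\le2\,\RS(f).
\]
\end{proposition}

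\begin{proof}
Extending the field does not change the function computed by a span program.
For the other two inequalities, take a device for $f$ with source $\sigma$ and
target $\tau$, and delete the arcs leaving $\tau$. Give each arc $a$ a weight
$\omega_a$. For a parity branching program the weights are $1\in\F_2$, and for
a network they are distinct indeterminates.

On input $x$, let $R$ be the weighted adjacency matrix of the open arcs. Then
$I-R$ is invertible, and the $(\sigma,\tau)$ entry of its inverse is the formal
sum of the weights of the open walks from $\sigma$ to $\tau$. This entry is
non-zero exactly when $f(x)=1$; for a network, this is because the monomial of
a path comes from no other walk. Row $\tau$ of $I-R$ is the unit vector
$e_\tau$. Expanding $e_\sigma$ in the basis of rows of $I-R$, we see that
$f(x)=1$ if and only if $e_\tau$ is spanned by $e_\sigma$ and the rows
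$v\ne\tau$.

Add a coordinate $e_a$ for every contact $a$. The span program has target
$e_\tau$. Its unlabelled vectors are $e_\sigma$ and, for every $v\ne\tau$,
\[
e_v-\sum_{\text{rectifiers }a\colon v\to v'}\omega_ae_{v'}
-\sum_{\text{contacts }a\text{ leaving }v}\omega_ae_a .
\]
A contact $a\colon v\to v'$ with label $\ell$ contributes $e_a-e_{v'}$ labelled
$\ell$ and $e_a$ labelled $\neg\ell$. Modulo the vectors with true labels, the
displayed vector is row $v$ of $I-R$. Hence the span program computes $f$.
\end{proof}

\subsection*{Limitations of Counting Subfunctions}

In the devices above for $\STCON_N$ and $\PATH_N$, every variable labels one
contact. A subfunction on $V$ is determined by the existence, or the parity, of
the connections between the source, the target and the $|V|$ remaining
contacts. So $\log r_V\le(|V|+2)^2$ for both functions. For a partition
$V_1,\dots,V_p$ of the variables, \Neci's bound has order
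$\sum_i\sqrt{\log r_{V_i}}$, which is $O(N^2)$ here. By~\cite[Section
6]{BGMS16}, the function $\sqrt{\log r}$ cannot be replaced in that bound by a
non-decreasing function of larger order. This is why we turn to covers and
identifiable sets.

\section{Switching-and-Rectifier Networks}

In this section we show that small networks have small covers. Call a path
$v_0,\dots,v_\ell$ in a digraph \emph{shortcut-free} if the digraph has no arc
$(v_i,v_j)$ with $j\ge i+2$. Arcs pointing backwards along the path are
allowed.

\begin{lemma}\label{lem:containers}
Let $G$ be a digraph on $w\ge2$ vertices and let $h\ge1$ be an integer. There
is a family of at most $w^{2h}$ subgraphs of $G$, each with at most $w^2/h+w$
arcs, such that every shortcut-free path of $G$ lies in one of them.
\end{lemma}

\begin{proof}
Write $\Gamma(a)$ for the set of out-neighbours of $a$. A \emph{fingerprint} is
a sequence $\varphi=((a_1,b_1),\dots,(a_r,b_r))$ of arcs of $G$ with distinct
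tails, where $0\le r<h$. There are at most $\sum_{r<h}w^{2r}\le w^{2h}$
fingerprints.

Given $\varphi$, let $U_0$ be the set of all vertices and let
$U_j=U_{j-1}\setminus\Gamma(a_j)$ for $j\in[r]$. Say that a vertex $a$ is
\emph{light at stage $j$} if $|\Gamma(a)\cap U_j|\le w/h$. The spanning
subgraph $H_\varphi$ has the following arcs:
\begin{enumerate}
\item the arcs listed in $\varphi$;
\item for each vertex $a$ that is light at some stage, the arcs from $a$ to
$\Gamma(a)\cap U_j$, where $j$ is the first such stage.
\end{enumerate}
Every out-degree in $H_\varphi$ is at most $w/h+1$, which gives the bound on
the number of arcs. Since the sets $U_j$ decrease, whenever $a$ is light at
stage $j$, the graph $H_\varphi$ contains all arcs of $G$ from $a$ into $U_j$.

Let $v_0,\dots,v_\ell$ be shortcut-free. Starting from the empty sequence, we
build a fingerprint by processing $i=0,\dots,\ell-1$ in order. We maintain the
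following invariant: if the sequence has length $j$ just before step $i$, then
$v_{i+1},\dots,v_\ell\in U_j$.
\begin{itemize}
\item If $v_i$ is light at stage $j$, do nothing. Since $v_{i+1}\in U_j$, the
arc $(v_i,v_{i+1})$ will belong to $H_\varphi$ however the sequence is
continued.
\item Otherwise, append $(v_i,v_{i+1})$. None of $v_{i+2},\dots,v_\ell$ lies in
$\Gamma(v_i)$, so they all remain in $U_{j+1}$.
\end{itemize}
Each appended arc removes more than $w/h$ vertices from the current set, so
fewer than $h$ arcs are appended. The final sequence $\varphi$ is thus a
fingerprint, and $H_\varphi$ contains the whole path.
\end{proof}

\begin{proposition}\label{prop:cover}
Let $\cF$ be a non-empty set of functions of $k\ge1$ variables such that
$\RS(g)\le s$ for all $g\in\cF$, and let $w=s+2$. For every integer $h\ge1$,
\[
\log\cov_{w^{-2h}}(\cF)\le s\log(2k)+2\Bigl(\frac{w^2}{h}+w\Bigr)\log w .
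\]
\end{proposition}

\begin{proof}
Consider pairs $(\lambda,H)$, where $\lambda$ assigns a literal to each element
of $[s]$ and $H$ is a loopless digraph on $\{0,\dots,s+1\}$. On input $y$, call
a vertex $i\in[s]$ \emph{active} if $\lambda(i)$ is true; the vertices $0$ and
$s+1$ are always active. Let $A(\lambda,H)$ be the set of inputs on which $H$
has a path of active vertices from $0$ to $s+1$.

Let $\cA$ be the family of all sets $A(\lambda,H)$ for which $H$ has at most
$d=\lfloor w^2/h+w\rfloor$ arcs. Such an $H$ is described by a list of $d$
ordered pairs of vertices, using loops as padding. Hence
$|\cA|\le(2k)^sw^{2d}$, and it remains to show that $\cA$ is a $w^{-2h}$-cover.

Let $g\in\cF$. Adding isolated contacts if needed, take a network for $g$ with
exactly $s$ contacts. Number them and let $\lambda$ record their labels. Regard
the source as the head of a fictitious contact $0$, and the target as the tail
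of a fictitious contact $s+1$. For distinct $i\le s$ and $j\ge1$, put the arc
$(i,j)$ in a digraph $G$ if a possibly empty path of rectifiers leads from the
head of $i$ to the tail of $j$. Then $A(\lambda,G)=g^{-1}(1)$.

For each $y\in g^{-1}(1)$, a shortest path of active vertices from $0$ to $s+1$
is shortcut-free in $G$. By Lemma~\ref{lem:containers}, a single subgraph $H$
with at most $d$ arcs contains such a path for at least a $w^{-2h}$ fraction of
these inputs $y$. So $|A(\lambda,H)|\ge w^{-2h}|g^{-1}(1)|$. Finally,
$A(\lambda,H)\subseteq g^{-1}(1)$ because $H$ is a subgraph of $G$.
\end{proof}

Comparing this bound with Lemma~\ref{lem:cover} gives our first separation.

\begin{theorem}\label{thm:rs}
For all sufficiently large $N$,
\[
\max_Y\RS(B_Y)\ge\frac{N^{3/2}}{12\log N}\qquad\text{and}\qquad
\RS(\PATH_N)\ge\frac{N^{5/2}}{12\log N}.
\]
\end{theorem}

\begin{proof}
Let $s=\max_Y\RS(B_Y)$ and $w=s+2$. For the first inequality we may assume that
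$w\le N^{3/2}$. Set
\[
h=\Bigl\lfloor\frac{N}{6\log N}\Bigr\rfloor\ge\frac{N}{7\log N},\qquad
t=\lceil N/2\rceil .
\]
Then $w^{2h}\le N^{3h}\le2^t$, so
$\cov_{2^{-t}}(\cB_N)\le\cov_{w^{-2h}}(\cB_N)$. By Lemma~\ref{lem:cover} and
Proposition~\ref{prop:cover} with $k=2N$,
\[
\Bigl(\frac N2-4\Bigr)^2-1
\le s\log(4N)+3\Bigl(\frac{w^2}{h}+w\Bigr)\log N
\le\frac{21\,w^2\log^2N}{N}+O(N^{3/2}\log N).
\]
For large $N$ this gives $21\,w^2\log^2N\ge N^3/5$. Hence
$w\ge N^{3/2}/(11\log N)$, and the first inequality follows.

By Lemmas~\ref{lem:blocks} and~\ref{lem:restrict}, a network for $\PATH_N$ has
at least $s$ contacts on each of $N$ disjoint sets of variables. This gives the
second inequality.
\end{proof}

\begin{corollary}
The parity of the number of triangles in a graph on $N$ vertices, and the
determinant of an $N\times N$ matrix over $\F_2$, both require
switching-and-rectifier networks of size $\Omega(N^{5/2}/\log N)$.
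\end{corollary}

\begin{proof}
On tripartite graphs with parts of size $\lfloor N/3\rfloor$, the first function
is the trace of $XYZ$ modulo $2$. Lemma~\ref{lem:blocks} holds for it with the
same proof, and we conclude as above.

For the determinant, let $N'=\lfloor(N-1)/4\rfloor$ and take the program for
$\PATH_{N'}$ from Proposition~\ref{prop:upper}. Merge its source with its
target, add isolated vertices until there are $N$ vertices, and put a loop on
every vertex except the merged one. The cycle covers of this digraph correspond
bijectively to the source--target paths of the program. So its adjacency
matrix, whose entries are constants and distinct variables, has determinant
$\PATH_{N'}$ over $\F_2$. Now apply Lemma~\ref{lem:restrict} and
Theorem~\ref{thm:rs}.
\end{proof}

\section{Acyclic Programs}

We now treat nondeterministic and parity branching programs together. When the
contacts are numbered in topological order, the jumps made by any
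source--target path add up to $s+1$. A small number of paths can therefore make
only a few long jumps in total, and the next proposition turns this into a
bound on identifiable sets.

\begin{proposition}\label{prop:identifiable}
Let $\M\in\{\NBP,\PBP\}$. Let $\cF$ be a non-empty $m$-identifiable set of
functions of $k\ge1$ variables such that $\M(g)\le s$ for all $g\in\cF$. Then
\[
\log|\cF|\le s\log(2k)+4(s+2)\sqrt m .
\]
\end{proposition}

\begin{proof}
Let $w=s+2$. We work over $\mathbb Q$ if $\M=\NBP$ and over $\F_2$ if
$\M=\PBP$. For each $g\in\cF$ choose a program with exactly $s$ contacts. Number
them $1,\dots,s$ so that the numbers increase along every path, which is
possible because the program is acyclic. There are at most $(2k)^s$ possible
sequences of labels. It is thus enough to show that $\log|\cF'|\le4w\sqrt m$
for a non-empty subset $\cF'$ whose programs all have the same sequence of
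labels.

Introduce indeterminates $z_{ij}$ for $0\le i<j\le s+1$. For an input $y$, put
\[
P_y(z)=\sum z_{i_0i_1}z_{i_1i_2}\cdots z_{i_{r-1}i_r},
\]
where the sum is over all sequences $0=i_0<i_1<\dots<i_r=s+1$ such that $y$
satisfies the labels of $i_1,\dots,i_{r-1}$. This polynomial is the same for all
members of $\cF'$. For $g\in\cF'$, let $a^g_{ij}$ be the number of possibly
empty paths of rectifiers from the head of contact $i$ to the tail of contact
$j$ in the program for $g$. As before, the head of $0$ is the source and the
tail of $s+1$ is the target. Then $P_y(a^g)$ counts the open source--target
paths, so in our field
\[
g(y)=1\iff P_y(a^g)\ne0 .
\]

Let $A_g$ be the set that identifies $g$, and let $Q_g=\prod_{y\in A_g}P_y$. For
$g,g'\in\cF'$, we have $Q_g(a^{g'})\ne0$ if and only if $g=g'$. Hence the
polynomials $Q_g$ are linearly independent.

Give $z_{ij}$ the weight $j-i$, and give a monomial the sum of the weights of
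its factors, counted with multiplicity. Every monomial of $P_y$ has weight
$s+1$, so every monomial of $Q_g$ has weight at most $mw$. Therefore
$|\cF'|\le\mu$, where $\mu$ is the number of monomials of weight at most $mw$.
There are at most $w$ indeterminates of each weight $d\ge1$, so for every
$\theta>0$,
\[
\mu\,e^{-\theta mw}\le\prod_{d\ge1}\bigl(1-e^{-\theta d}\bigr)^{-w}.
\]
Taking natural logarithms and using $e^x-1\ge x$, we obtain
\[
\ln\mu\le\theta mw+w\sum_{d\ge1}\sum_{p\ge1}\frac{e^{-\theta dp}}{p}
=\theta mw+w\sum_{p\ge1}\frac1{p\,(e^{\theta p}-1)}
\le\theta mw+\frac{\pi^2w}{6\theta}.
\]
Choose $\theta=1/\sqrt m$. Since $(1+\pi^2/6)/\ln2<4$, we get
$\log\mu\le4w\sqrt m$.
\end{proof}

Applying this to the functions of Lemma~\ref{lem:gadget} gives our second
separation.

\begin{theorem}\label{thm:acyclic}
For all sufficiently large $N$, there is a function $g$ of at most $N$
variables with
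\[
\RS(g)\le N\qquad\text{and}\qquad
\NBP(g),\ \PBP(g)\ge N^{3/2}\,2^{-O(\sqrt{\log N})}.
\]
Moreover,
\[
\NBP(\STCON_N),\ \PBP(\STCON_N)\ge N^{5/2}\,2^{-O(\sqrt{\log N})}.
\]
\end{theorem}

\begin{proof}
Apply Lemma~\ref{lem:gadget} with $q=\lfloor cN/\log N\rfloor$, where the
constant $c>0$ is small enough that $|W|,|V|\le N-2$. Let
\[
s=\bigl\lfloor T\sqrt q/10\bigr\rfloor-2\ \ge\ N^{3/2}\,2^{-O(\sqrt{\log N})}.
\]
For large $N$ we have $\log(2|V|)\le\sqrt q$. For either choice of
$\M\in\{\NBP,\PBP\}$, the functions $g_D$ with $\M(g_D)\le s$ form a
$q$-identifiable set. By Proposition~\ref{prop:identifiable}, there are at most
$2^{5(s+2)\sqrt q}\le2^{qT/2}$ of them. Since $2\cdot2^{qT/2}<2^{qT}$, some
$g=g_D$ satisfies both $\NBP(g)>s$ and $\PBP(g)>s$. Proposition~\ref{prop:upper}
gives $\RS(g)\le|V|\le N$, which proves the first statement.

Now take a nondeterministic or parity branching program of size $C$ for
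$\STCON_N$. Choose an injection $\iota\colon W\to\{3,\dots,N\}$ uniformly at
random. Any given arc lies in $\iota(V)$ with probability at most
\[
\frac{|V|}{(N-2)(N-3)}\le\frac1{N-3}.
\]
So we can fix $\iota$ such that at most $C/(N-3)$ contacts are labelled by
literals on $\iota(V)$. Set to $1$ the arcs of $\iota(D)$ and the two arcs
$1\to\iota(\sigma)$ and $\iota(\tau)\to2$. Set to $0$ all other arcs outside
$\iota(V)$. The resulting subfunction is $g_D$, up to the names of its
variables. By Lemma~\ref{lem:restrict}, $C/(N-3)>s$, which proves the second
statement.
\end{proof}

\begin{corollary}
Deciding whether a bipartite graph with $N$ vertices on each side has a perfect
matching requires nondeterministic and parity branching programs of size
$N^{5/2}\,2^{-O(\sqrt{\log N})}$.
\end{corollary}

\begin{proof}
We use the usual reduction. Given a digraph on $[N+1]$, take the vertices other
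than $2$ on the left and the vertices other than $1$ on the right. Join $u$ on
the left to $v$ on the right if $u=v$ or if $(u,v)$ is an arc. A path from $1$
to $2$ extends to a perfect matching by means of the edges with $u=v$.
Conversely, following a perfect matching from vertex $1$ traces a path that
ends at $2$. So $\STCON_{N+1}$, deprived of the irrelevant arcs that enter $1$
or leave $2$, is a subfunction of the matching function. Now apply
Lemma~\ref{lem:restrict} and Theorem~\ref{thm:acyclic}.
\end{proof}

\section{Conclusion}

We have shown that allowing cycles, and then passing from connectivity to
linear dependence, can each save a polynomial factor in size. In both cases a
function of $n$ variables with linear size in the stronger model can require
size $n^{3/2-o(1)}$ in the weaker one, and an explicit such function can
require size $n^{5/4-o(1)}$. These explicit bounds are smaller than the bound
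$\Omega(n^{3/2}/\log n)$ known for other functions. Their interest is that they
hold in one model and fail in the next.

Several gaps remain. The worst-case cost of removing the cycles from a network
of size $s$ now lies between $s^{3/2-o(1)}$ and $s^2$, and $\NBP(\STCON_N)$ lies
between $N^{5/2-o(1)}$ and $O(N^3)$. We also do not know whether some function
with networks of linear size requires span programs of size $n^{1+\Omega(1)}$
over $\F_2$.

\end{document}
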